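\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Vemb}{\mathcal{V}_{\mathrm{emb}}}
\newcommand{\ACE}{\mathcal{ACE}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\nul}{\operatorname{null}}
\newcommand{\dist}{\operatorname{dist}}

\title[Degree and Morse inequalities for self-expanders]{The total degree and Morse inequalities for asymptotically conical self-expanders}
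\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bernstein and Wang showed that the signed count of self-expanders asymptotic to a cone is invariant under deformations of the cone, provided a certain projection is proper. For $2\le n\le 6$ we count the self-expanders of all topological types in $\R^{n+1}$ together and assume no properness. The signed count equals one whenever it is defined, and for a generic cone the strong Morse inequalities hold, whether or not the number of self-expanders is finite. In $\R^3$ we also compute the degree of every component of the space of self-expanders. As an application, a cone in $\R^4$ over a surface of odd genus has self-expanders of arbitrarily large index as soon as an isometry exchanges its two sides.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{self-expander} is a smooth, properly embedded hypersurface $\Sigma\subset\R^{n+1}$ that solves
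\begin{equation}\label{ExpEqn}
\mathbf{H}_\Sigma=\tfrac12\x^\perp .
\end{equation}
Equivalently, $t\mapsto\sqrt t\,\Sigma$ is a mean curvature flow. Self-expanders describe the self-similar ways in which a flow can leave a cone, and one cone may admit several of them \cite{AIC}. This paper is about counting them.

Fix integers $n,k\ge2$ and $\alpha\in(0,1)$. By a \emph{link} we mean a non-empty, closed, embedded $C^{k,\alpha}$-hypersurface $\sigma\subset\Sph^n$. Let $\cE(\sigma)$ be the set of self-expanders asymptotic to the cone $\cC[\sigma]$ over $\sigma$. Links and self-expanders need not be connected. Fix a reference link $\sigma_0$. Let $\Vemb$ be the set of nowhere vanishing $\varphi\in C^{k,\alpha}(\sigma_0;\R^{n+1})$ for which $\varphi/|\varphi|$ is an embedding, and let $\sigma_\varphi$ be the image of that embedding. Set
$$
\cM=\{(\varphi,\Sigma)\colon \varphi\in\Vemb,\ \Sigma\in\cE(\sigma_\varphi)\},\qquad \Pi(\varphi,\Sigma)=\varphi .
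$$
The space $\cM$ is a disjoint union of the Banach manifolds $\ACE^{k,\alpha}_n(\Gamma)$ of Bernstein and Wang \cite{BWSpace}, one for each topological type $\Gamma$. A point $\varphi$ is a regular value of $\Pi$ exactly when every $\Sigma\in\cE(\sigma_\varphi)$ is \emph{non-degenerate}, meaning that its nullity $\nul(\Sigma)$ is zero. For $\cU\subset\cM$ open and $\varphi$ a regular value of $\Pi|_\cU$ with finite preimage, put
$$
\deg(\Pi|_\cU,\varphi)=\sum_{(\varphi,\Sigma)\in\cU}(-1)^{\ind(\Sigma)},
$$
where $\ind$ is the Morse index. The main theorem of \cite{BWDegree} says that this number is the same for all regular values in a connected open set $\cV$, provided $\Pi|_\cU\colon\cU\to\cV$ is proper.

That theorem does not give the value of the degree, and its hypothesis can fail. In $\R^3$ one cone can have self-expanders of unbounded genus, by Shao--Zou \cite{SZ} and Hoffman--Mart\'in--White \cite{HMW}. In $\R^4$ properness fails even within one topological type, at the cone over the Clifford torus \cite{Ilmanen}. We show that when all types are counted together the hypothesis can be dropped, the degree can be computed, and the resulting identity is the last of a sequence of inequalities.

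For an integer $m\ge 0$, let $c_m(\varphi)$ be the number of elements of $\cE(\sigma_\varphi)$ of index $m$, and let
\begin{align*}
\cM_m&=\{(\varphi,\Sigma)\in\cM\colon \ind(\Sigma)\le m\},\\
\cR_m&=\{\varphi\colon \text{every $\Sigma\in\cE(\sigma_\varphi)$ with $\ind(\Sigma)\le m$ is non-degenerate}\},\\
\cG_m&=\{\varphi\colon \text{no $\Sigma\in\cE(\sigma_\varphi)$ has $\ind(\Sigma)\le m\le\ind(\Sigma)+\nul(\Sigma)$}\}.
\end{align*}

\begin{thm}\label{MainThm}
Let $2\le n\le6$ and $m\ge0$.
\begin{enumerate}
\item\label{I1} The set $\cM_m$ is closed and $\Pi\colon\cM_m\to\Vemb$ is proper. The set $\cR_m$ is open and dense in $\Vemb$, and on it $c_0,\dots,c_m$ are finite and locally constant.
\item\label{I2} For every $\varphi\in\cR_m$,
\begin{equation}\label{MorseEqn}
c_m(\varphi)-c_{m-1}(\varphi)+\dots+(-1)^mc_0(\varphi)\ge(-1)^m .
\end{equation}
\item\label{I3} For every regular value $\varphi$ of $\Pi$ with finite preimage,
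$$
\deg(\Pi,\varphi)=\sum_{\Sigma\in\cE(\sigma_\varphi)}(-1)^{\ind(\Sigma)}=1 .
$$
\item\label{I4} The set $\cG_m$ is open. If $\cV\subset\cG_m$ is non-empty, open and connected, then $\cU=\cM_m\cap\Pi^{-1}(\cV)$ is open and $\Pi|_\cU\colon\cU\to\cV$ is proper of degree $1$.
\end{enumerate}
\end{thm}

Thus at every regular value, with finite preimage or not,
$$
\sum_{\Sigma\in\cE(\sigma_\varphi)}t^{\ind(\Sigma)}=1+(1+t)q(t)
$$
for a formal power series $q$ with non-negative integer coefficients.

The model for \eqref{MorseEqn} is the theorem of Marques--Montezuma--Neves \cite{MMN} on compact minimal hypersurfaces with prescribed boundary, and our proof rests on their result. Self-expanders have been obtained as limits of solutions of Plateau problems in large balls by Ilmanen \cite{Ilmanen} and Ding \cite{Ding}, and more recently in \cite{SZ,HMW,MW}. Such a limit proves existence but need not preserve a count, since compact solutions may merge and complete ones may be missed. The main step here is to choose the boundary data so that, up to any given index, the compact and complete solutions are in an index-preserving bijection.

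In $\R^3$ the map $\Pi$ is proper on each topological type \cite{BWCompact}, and its degree for annuli was found to be zero in \cite{BWDegree}. We determine the degree of every type, and in fact of every component. For the compact analogue see White \cite{WhiteMD} and Hoffman--White \cite{HW}.

\begin{thm}\label{SurfaceThm}
Let $n=2$ and let $\cV$ be a component of $\Vemb$. One component of $\Pi^{-1}(\cV)$ has degree $1$ and consists of unions of disks. All other components have degree $0$. In particular, the degree of $\Pi$ on $\ACE_2^{k,\alpha}(\Gamma)$ is $1$ if every component of $\Gamma$ is a disk, and is $0$ otherwise.
\end{thm}

As an application of Theorem \ref{MainThm}, one discrete symmetry can force a cone to have infinitely many smooth self-similar evolutions.

\begin{thm}\label{AppThm}
Let $n\in\{3,5\}$ and let $\sigma\subset\Sph^n$ be a link whose Euler characteristic is divisible by $4$. Suppose some $T\in O(n+1)$ preserves $\sigma$ and exchanges its two sides. Then for every $m\ge0$ there are at least two $\Sigma\in\cE(\sigma)$ with
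$$
\ind(\Sigma)\le m\le\ind(\Sigma)+\nul(\Sigma).
$$
Moreover, the index is unbounded on $\cE(\sigma)$, so $\cE(\sigma)$ is infinite.
\end{thm}

Neither the sum over all types nor the restriction on the dimension can be removed from Theorem \ref{MainThm}.

\begin{prop}\label{SharpProp}
\begin{enumerate}
\item For $3\le n\le6$ there is a $\Gamma$ such that the restriction of $\Pi$ to $\ACE_n^{k,\alpha}(\Gamma)$ has two regular values in the same component of $\Vemb$, both with finite preimage, at which the degrees are $1$ and $0$.
\item For $n\ge7$ there is a smooth link $\sigma$ with $\cE(\sigma)=\emptyset$.
\end{enumerate}
\end{prop}

\begin{rem}
Theorem \ref{AppThm} applies to every connected surface of odd genus in $\Sph^3$ that contains a great circle and is invariant under the half-turn about it. This infinite-dimensional family includes the Clifford torus. For that link, and for other low-dimensional minimal cones over products of spheres, Angenent, Ilmanen and Vel\'azquez found infinitely many self-expanders by reducing to an ODE; see \cite{Ilmanen}. Theorem \ref{AppThm} needs neither minimality nor a continuous symmetry.
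\end{rem}

\begin{rem}
By Theorem \ref{MainThm}\eqref{I4}, a cone with two distinct stable self-expanders has one with $\ind\le1\le\ind+\nul$. The mountain-pass theorem of \cite{BWMountain} starts from two strictly stable self-expanders that bound a domain, and finds a third one between them. Our statement needs no ordering and controls the index, but does not locate the solution. By Theorem \ref{SurfaceThm}, a non-degenerate self-expander in $\R^3$ that is not a union of disks always shares its cone with a second self-expander in the same component of $\cM$.
\end{rem}

\section{Notation and background}

\subsection{Basic notions}
Let $B_R\subset\R^{n+1}$ be the open ball of radius $R$ about the origin, with $B_\infty=\R^{n+1}$. Solutions of \eqref{ExpEqn} are the minimal hypersurfaces of the metric $g^E=e^{|\x|^2/(2n)}g_{\mathrm{eucl}}$. On such a solution write $\mathscr L_\Sigma=\Delta_\Sigma+\frac12\x\cdot\nabla_\Sigma$. For a function $F$ on $\R^{n+1}$,
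\begin{equation}\label{DriftEqn}
\mathscr L_\Sigma F=\operatorname{tr}_{T\Sigma}D^2F+\tfrac12\x\cdot DF .
\end{equation}
In particular, $\psi=|\x|^2+2n$ satisfies
\begin{equation}\label{PsiEqn}
\mathscr L_\Sigma\psi=\psi\quad\text{and}\quad\Delta_\Sigma\psi=2n+|\x^\perp|^2 .
\end{equation}

The precise meaning of $\Sigma\in\cE(\sigma)$ is that $\Sigma$ is a self-expander and $\cH^n\lfloor\rho\Sigma\to\cH^n\lfloor\cC[\sigma]$ as $\rho\to0^+$. This does not involve $k$ or $\alpha$. We also write $\cE_\infty(\sigma)$ for $\cE(\sigma)$. For $R<\infty$ and $\sigma$ smooth, $\cE_R(\sigma)$ is the set of smooth, compact, embedded solutions of \eqref{ExpEqn} in $\bar B_R$ with boundary $R\sigma$. By \eqref{PsiEqn} and the maximum principle, such a solution has no closed component, and it meets $\partial B_R$ transversally and only along its boundary.

The complement of a link is the disjoint union of two open sets $\omega_\pm\subset\Sph^n$ with $\partial\omega_\pm=\sigma$, its \emph{sides}. Let $\Omega_\pm\subset\R^{n+1}\setminus\{\mathbf0\}$ be the cones over them. In the same way $\Sigma\in\cE_R(\sigma)$ has two sides $U_\pm\subset B_R$. We label them so that for each $p\in\omega_\pm$ one has $\rho p\in U_\pm$ as $\rho\to R$.

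\subsection{Index and nullity}
The Jacobi operator of $\Sigma$ and its quadratic form are
$$
L_\Sigma=\mathscr L_\Sigma+|A_\Sigma|^2-\tfrac12,\qquad
Q_\Sigma[f]=\int_\Sigma\left(|\nabla f|^2+(\tfrac12-|A_\Sigma|^2)f^2\right)e^{|\x|^2/4}.
$$
Let $W(\Sigma)$ be the completion of $C_c^\infty(\Sigma\setminus\partial\Sigma)$ with respect to $\int(|\nabla f|^2+f^2)e^{|\x|^2/4}$. Multiplying the first identity in \eqref{PsiEqn} by $f^2e^{|\x|^2/4}$ and integrating by parts gives, as in \cite[Proposition A.1]{BWDegree},
\begin{equation}\label{PoincareEqn}
\int_\Sigma|\x|^2f^2e^{|\x|^2/4}\le16\int_\Sigma|\nabla f|^2e^{|\x|^2/4},\qquad f\in W(\Sigma).
\end{equation}
For $\Sigma\in\cE_R(\sigma)$ the operator $-L_\Sigma$ with form domain $W(\Sigma)$ has discrete spectrum; see \cite[Section 4]{BWDegree} for $R=\infty$. The number of negative eigenvalues is $\ind(\Sigma)$ and the dimension of the kernel is $\nul(\Sigma)$.

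\subsection{Asymptotically conical self-expanders}
We use the following description of the ends.

\begin{prop}[{\cite[Proposition 3.3]{BWCompact}}]\label{EndProp}
For each link $\sigma$ there are $\rho_0$ and $C$ such that, outside $B_{\rho_0}$, every $\Sigma\in\cE(\sigma)$ satisfies $|A_\Sigma|\le C|\x|^{-1}$ and is the normal graph over $\cC[\sigma]$ of a function $f$ with $|f|+|\nabla f|\le C|\x|^{-1}$. The constants are uniform along a $C^2$-convergent sequence of links. Moreover, $\Sigma$ is $C^{k,\alpha}_*$-asymptotically conical in the sense of \cite{BWSpace}. If $\sigma$ is smooth, then $\rho\Sigma\to\cC[\sigma]$ in $C^\infty_{loc}(\R^{n+1}\setminus\{\mathbf0\})$ as $\rho\to0^+$.
\end{prop}

Give $\cM$ the metrizable topology of $C^{k,\alpha}$ convergence of $\varphi$ and weak convergence of $\cH^n\lfloor\Sigma$. By Allard's theorem \cite{Allard}, the latter is the same as $C^\infty_{loc}$ convergence, which in this paper always means with multiplicity one.

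An element of $\ACE_n^{k,\alpha}(\Gamma)$ is a class of asymptotically conical embeddings $\mathbf f$ of $\Gamma$ onto a self-expander. The class is determined by the image $\mathbf f(\Gamma)$ and the \emph{trace at infinity} of $\mathbf f$, which is the blow-down of $\mathbf f$ restricted to the link of $\Gamma$. By \cite[Section 4]{BWCompact}, a sequence converges in this space exactly when the traces converge in $C^{k,\alpha}$ to a parameterization of an embedded cone and the images converge in $C^\infty_{loc}$.

Given $(\varphi,\Sigma)\in\cM$, extending a map on $\sigma_\varphi$ homogeneously with degree one and composing with $\varphi$ is a linear isomorphism of $C^{k,\alpha}(\sigma_\varphi;\R^{n+1})$ onto $C^{k,\alpha}(\sigma_0;\R^{n+1})$. It identifies $\ACE_n^{k,\alpha}(\Sigma)$ with a closed subset of $\cM$, which we call a \emph{type}. The types partition $\cM$, and they are also open. Indeed, if $(\varphi_i,\Sigma_i)\to(\varphi,\Sigma)$, then for large $i$ the graphs of Proposition \ref{EndProp} and the graph of $\Sigma_i$ over a compact part of $\Sigma$ patch together to a parameterization of $\Sigma_i$ by $\Sigma$ with the required trace. The results of Bernstein and Wang therefore read as follows.

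\begin{thm}\label{BWThm}
\begin{enumerate}
\item \cite[Theorem 1.1]{BWSpace} $\cM$ is a smooth Banach manifold, $\Pi$ is a smooth Fredholm map of index $0$, and the kernel of $D\Pi$ at $(\varphi,\Sigma)$ has dimension $\nul(\Sigma)$.
\item \cite[Theorem 1.1]{BWDegree} If $\cU\subset\cM$ is open, $\cV\subset\Vemb$ is open and connected, and $\Pi|_\cU\colon\cU\to\cV$ is proper, then $\deg(\Pi|_\cU,\varphi)$ is the same for all regular values $\varphi\in\cV$.
\item \cite[Theorem 1.2]{BWCompact} If $n=2$, then $\Pi$ is proper on each type.
\end{enumerate}
\end{thm}

Item (2) is proved in \cite{BWDegree} for a single type. The form above follows by summing, because a compact fiber meets only finitely many types.

\subsection{The Plateau problem}
Let $M^{n+1}$, $2\le n\le 6$, be a compact Riemannian manifold with strictly convex boundary and no closed minimal hypersurface. Let $\gamma\subset\partial M$ be a smooth closed hypersurface that bounds. Marques, Montezuma and Neves \cite[Theorem 1.2]{MMN} prove that the embedded minimal hypersurfaces with boundary $\gamma$ satisfy the strong Morse inequalities, provided all of them are non-degenerate. As they note, this proviso holds for generic $\gamma$ by \cite{WhiteEI}. The manifold $(\bar B_R,g^E)$ satisfies the hypotheses, by \eqref{PsiEqn} and because the conformal factor increases with $|\x|$. This gives the following.

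\begin{thm}[\cite{MMN}]\label{MMNThm}
Let $2\le n\le6$ and $R<\infty$. For a $C^\infty$-dense set of smooth links $\sigma$, the numbers $c_j$ of elements of $\cE_R(\sigma)$ of index $j$ satisfy \eqref{MorseEqn} for all $m\ge0$.
\end{thm}

\section{Compactness under an index bound}

In this section compact and complete self-expanders are treated together. We begin with two standard estimates.

\begin{lem}\label{AprioriLem}
Let $R\in(0,\infty]$, $\Sigma\in\cE_R(\sigma)$ and $\cC=\cC[\sigma]$.
\begin{enumerate}
\item Every point of $\Sigma$ is within distance $\sqrt{2n}$ of $\cC$. Every point of $\Omega_\pm\cap B_R$ at a greater distance from $\cC$ lies in $U_\pm$.
\item $\cH^n(\Sigma\cap B_\rho)\le\cH^n(\cC\cap B_\rho)$ for all $\rho<R$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $x_0\in\Sigma$ and $d=\dist(x_0,\cC)$. Along the flow $\sqrt t\,\Sigma$, $0<t\le1$, the proper function $|\x-x_0|^2+2nt$ solves the heat equation. It is at least $d^2$ on the boundary of the flow, if there is one, because that boundary stays on $\cC$. Its infimum is at least $d^2-o(1)$ as $t\to0$, because $\Sigma$ lies within a bounded distance of $\cC$. The minimum principle at $(x_0,1)$ gives $2n\ge d^2$. If $\dist(x,\cC)>\sqrt{2n}$, then the outward ray from $x$ misses $\Sigma$. This proves (1).

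By \eqref{PsiEqn} and the divergence theorem, for almost every $\rho<R$, and for $\rho=R$ if $R<\infty$,
\begin{equation}\label{MonoEqn}
n\,\cH^n(\Sigma\cap B_\rho)+\frac12\int_{\Sigma\cap B_\rho}|\x^\perp|^2\le\rho\,\cH^{n-1}(\Sigma\cap\partial B_\rho).
\end{equation}
Hence $\rho^{-n}\cH^n(\Sigma\cap B_\rho)$ is non-decreasing, by the co-area formula. This much holds for every self-expander. The limit as $\rho\to R$ is at most $\cH^{n-1}(\sigma)/n$, by \eqref{MonoEqn} if $R<\infty$ and by definition if $R=\infty$. This proves (2).
\end{proof}

\begin{prop}\label{CompactProp}
Let $2\le n\le6$. Suppose $\sigma_i\to\sigma$ in $C^2$, $R_i\in(0,\infty]$ tend to $\infty$, and $\Sigma_i\in\cE_{R_i}(\sigma_i)$ have index at most $m$. Then a subsequence converges in $C^\infty_{loc}$ to some $\Sigma\in\cE(\sigma)$ of index at most $m$.
\end{prop}

\begin{proof}
The $\Sigma_i$ are embedded $g^E$-minimal hypersurfaces with bounded index and, by Lemma \ref{AprioriLem}, locally bounded area. We apply Sharp's compactness theorem \cite{Sharp}, whose proof from the Schoen--Simon estimates \cite{SS} is local. It gives a subsequence that converges as varifolds, and locally in the Hausdorff sense, to a smooth properly embedded $g^E$-minimal hypersurface $\Sigma$ with a positive integer multiplicity on each component. Let $\mu\ge\cH^n\lfloor\Sigma$ be the limit measure and let $\cC=\cC[\sigma]$. Lemma \ref{AprioriLem} gives
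\begin{equation}\label{MassEqn}
\cH^n(\Sigma\cap B_\rho)\le\mu(B_\rho)\le\cH^n(\cC\cap B_\rho)\quad\text{for all }\rho .
\end{equation}

Label the sides of $\sigma_i$ so that they converge to those of $\sigma$. After passing to a further subsequence, the positive sides of $\Sigma_i$ converge in $L^1_{loc}$ to a set $U$. The function $\mathbf 1_U$ is locally constant off $\Sigma$, so $|D\mathbf 1_U|\le\cH^n\lfloor\Sigma$. By Lemma \ref{AprioriLem}, $U$ agrees with $\Omega_+$ outside the $\sqrt{2n}$-neighborhood of $\cC$. Hence $\rho U\to\Omega_+$ in $L^1_{loc}$ as $\rho\to0^+$. By lower semicontinuity of perimeter, every subsequential limit of $\cH^n\lfloor\rho\Sigma$ is at least $\cH^n\lfloor\cC$, and by \eqref{MassEqn} it equals $\cH^n\lfloor\cC$. Thus $\Sigma\in\cE(\sigma)$.

It now follows from \eqref{MassEqn} that $\mu(B_\rho)-\cH^n(\Sigma\cap B_\rho)=o(\rho^n)$ as $\rho\to\infty$. By monotonicity, each component of $\Sigma$ has area at least $c\rho^n$ in $B_\rho$ for some $c>0$ and all large $\rho$. So every multiplicity is one, and the convergence is smooth by Allard's theorem. Finally, a finite-dimensional space of compactly supported functions on which $Q_\Sigma$ is negative definite can be transplanted to $\Sigma_i$ for large $i$. Hence $\ind(\Sigma)\le m$.
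\end{proof}

\begin{lem}\label{SpectralLem}
Let $R_i\in(0,\infty]$ tend to $\infty$ and let $\Sigma_i\in\cE_{R_i}(\sigma_i)$ converge in $C^\infty_{loc}$ to $\Sigma\in\cE(\sigma)$. If $\sup_i\sup_{\Sigma_i}|A_{\Sigma_i}|<\infty$, then for large $i$
$$
\ind(\Sigma)\le\ind(\Sigma_i)\le\ind(\Sigma_i)+\nul(\Sigma_i)\le\ind(\Sigma)+\nul(\Sigma).
$$
In particular, on $\cM$ the function $\ind$ is lower semicontinuous and $\ind+\nul$ is upper semicontinuous.
\end{lem}

\begin{proof}
The first inequality follows by transplanting, as above. Suppose that along a subsequence $-L_{\Sigma_i}$ has $d$ eigenfunctions with non-positive eigenvalues, orthonormal for the weight $e^{|\x|^2/4}$. The curvature bound controls the eigenvalues and the weighted Dirichlet integrals. By \eqref{PoincareEqn}, each of these eigenfunctions $f$ satisfies
$$
\int_{\Sigma_i\setminus B_\rho}f^2e^{|\x|^2/4}\le C\rho^{-2}
$$
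with $C$ independent of $i$ and $\rho$. By interior estimates they subconverge locally smoothly to eigenfunctions of $-L_\Sigma$ in $W(\Sigma)$ with non-positive eigenvalues. The displayed bound shows that the limits are orthonormal. So $d\le\ind(\Sigma)+\nul(\Sigma)$. For a convergent sequence in $\cM$, the curvature bound is supplied by Proposition \ref{EndProp}.
\end{proof}

\section{Approximation by compact self-expanders}\label{ApproxSec}

Throughout this section $\sigma$ is a smooth link, $\cC=\cC[\sigma]$, and $N$ is the unit normal of $\cC$ pointing out of $\Omega_+$. We show that a non-degenerate element of $\cE(\sigma)$ is approximated by exactly one solution of a suitable Plateau problem in each large ball.

\subsection{Graphs over the cone}
For $y\in\cC$, $r=|y|$ and $|s|/r$ small, set
$$
X(y,s)=\cos(s/r)\,y+r\sin(s/r)\,N(y).
$$
Then $(y,s)$ are coordinates on a conical neighborhood of $\cC$. In them $|\x|=r$, and the position vector field is $r\partial_r+s\partial_s$. From now on the \emph{graph} of a function $u$ on part of $\cC$ is the set $\{s=u(y)\}$. With $F=u(y)-s$ and $\nu=DF/|DF|$, define
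\begin{equation}\label{LevelEqn}
\cN[u]=\left.\left(\Delta F-D^2F(\nu,\nu)+\tfrac12\x\cdot DF\right)\right|_{F=0}
=\left.|DF|\left(\operatorname{div}\nu+\tfrac12\x\cdot\nu\right)\right|_{F=0}.
\end{equation}
The graph solves \eqref{ExpEqn} exactly when $\cN[u]=0$. Since $X$ is homogeneous of degree one,
\begin{equation}\label{NEqn}
\cN[u]=a\cdot\nabla^2u+r^{-1}b+\tfrac12(r\partial_ru-u),
\end{equation}
where $a$ and $b$ are smooth functions of $(y/r,u/r,\nabla u)$. At $(y/r,0,0)$, the tensor $a$ is the inverse metric of $\cC$ and $r^{-1}b=-\operatorname{div}_\cC N$. Note that the only unbounded coefficient in \eqref{NEqn} multiplies a linear term.

By Proposition \ref{EndProp}, each $\Sigma\in\cE(\sigma)$ is, outside a ball, the graph of a function $u_\Sigma$ that satisfies
\begin{equation}\label{DecayEqn}
u=O(r^{-1})\quad\text{and}\quad\nabla^ju=o(r^{1-j})\ \text{ for all }j\ge1 .
\end{equation}

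\begin{lem}\label{FastLem}
If $u$ and $u'$ solve $\cN=0$ for large $r$ and satisfy \eqref{DecayEqn}, then $\nabla^j(u-u')=O(e^{-r})$ for all $j\ge0$.
\end{lem}

\begin{proof}
By \eqref{NEqn}, $w=u-u'$ solves
$$
\tilde a\cdot\nabla^2w+\tilde b\cdot\nabla w+\tfrac12r\partial_rw+(\tilde c-\tfrac12)w=0 .
$$
Here $\tilde a$ is uniformly elliptic, $\tilde a,\tilde b,\tilde c$ are bounded with all their derivatives, and $\tilde c\to0$. For large $r$ the function $e^{-2r}$ is a supersolution. As $w\to0$, the maximum principle gives $|w|\le Ce^{-2r}$. Schauder estimates on balls of radius $1/r$ then give $|\nabla^jw|\le C_jr^je^{-2r}$.
\end{proof}

The next lemma compares a graph with a self-expander that is not assumed to be a graph.

\begin{lem}\label{CompareLem}
For each $K>0$ there is a $\rho_1$ with the following property. Let $\rho_1\le\rho<R<\infty$, and let $u$ solve $\cN[u]=0$ on $\{\rho\le r\le R\}$ with $\|u\|_{C^2}\le1$. Let $S\subset\bar B_R$ be a compact solution of \eqref{ExpEqn} with $\partial S\subset\partial B_R$ and $S\setminus B_\rho\subset\{|s|\le K\}$. Then the maximum of $|s-u(y)|$ over $S\setminus B_\rho$ is attained on $\partial B_\rho\cup\partial B_R$.
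\end{lem}

\begin{proof}
For a constant $c$ with $|c|\le K+1$, equation \eqref{NEqn} gives
$$
\left|\cN[u+c]+\tfrac c2\right|\le C|c|r^{-1}\le\tfrac14|c|
$$
if $\rho_1$ is large. Suppose $s-u(y)$ has a positive maximum $c$ at a point of $S$ with $\rho<r<R$. Then $F=u+c-s$ restricted to $S$ has a local minimum $0$ there, and $DF$ is normal to $S$. By \eqref{DriftEqn}, at that point
$$
0\le\mathscr L_SF=\cN[u+c]\le-c/4,
$$
which is absurd. A negative minimum is excluded in the same way.
\end{proof}

\subsection{A uniform linear estimate}
Write $\Sigma_R=\Sigma\cap\bar B_R$.

\begin{lem}\label{LinearLem}
Let $\Sigma\in\cE(\sigma)$ be non-degenerate.
\begin{enumerate}
\item Every bounded solution of $L_\Sigma f=0$ on $\Sigma$ vanishes.
\item There is a $C$ such that for all large $R$ and all $f\in C^2(\Sigma_R)$,
$$
\sup_{\Sigma_R}|f|\le C\Big(\sup_{\Sigma_R}|L_\Sigma f|+\sup_{\partial\Sigma_R}|f|\Big).
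$$
\end{enumerate}
\end{lem}

\begin{proof}
Choose $\rho$ so that $|A_\Sigma|^2\le\frac14$ outside $B_\rho$. Let $G=e^{-|\x|^2/4}$. By \eqref{PsiEqn}, $\mathscr L_\Sigma G\le-\frac n2G$ and $\mathscr L_\Sigma\psi^{1/8}\le\frac18\psi^{1/8}$. So $G$ and $\psi^{1/8}$ are supersolutions of $L_\Sigma$ outside $B_\rho$. If $f$ is a bounded solution, the maximum principle gives $|f|\le CG+\epsilon\psi^{1/8}$ there, with $C$ independent of $\epsilon>0$. Hence $|f|\le CG$ and $\int f^2e^{|\x|^2/4}<\infty$. Testing the equation against $f$ times a squared cutoff shows that $f\in W(\Sigma)$. So $f=0$.

If (2) fails, there are $R_i\to\infty$ and $f_i$ with $\max f_i=\max|f_i|=1$ such that $L_\Sigma f_i$ and $f_i|_{\partial\Sigma_{R_i}}$ tend to zero uniformly. At an interior maximum point outside $B_\rho$ one would have $L_\Sigma f_i\le-\frac14$. So for large $i$ the maximum is attained in $B_\rho$. By interior $W^{2,p}$ estimates a subsequence converges locally uniformly to a non-zero bounded solution of $L_\Sigma f=0$, contradicting (1).
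\end{proof}

\subsection{Existence and uniqueness of the approximation}
Fix $\Sigma_*\in\cE(\sigma)$. For large $R$, call $\gamma\subset\partial B_R$ \emph{admissible} if it is the graph over $R\sigma$ of a smooth function $g$ with
$$
\|g-u_{\Sigma_*}\|_{C^3(R\sigma)}<e^{-R}.
$$
The admissible boundaries form a neighborhood of $\Sigma_*\cap\partial B_R$. As $R\to\infty$, the links $R^{-1}\gamma$ converge to $\sigma$ in $C^2$, and they lie within $O(R^{-2})$ of $\sigma$. The reason for this choice is that, by Lemma \ref{FastLem}, $\gamma$ is exponentially close to \emph{every} element of $\cE(\sigma)$. This absorbs the polynomial loss in the estimates caused by the drift term.

\begin{prop}\label{ApproxProp}
Let $\Sigma\in\cE(\sigma)$ be non-degenerate. Let $R_i\to\infty$ be finite and let $\gamma_i=R_i\sigma_i$ be admissible. For large $i$ there are $\Sigma^{(i)}\in\cE_{R_i}(\sigma_i)$ such that:
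\begin{enumerate}
\item $\Sigma^{(i)}\to\Sigma$ in $C^\infty_{loc}$, and $\ind(\Sigma^{(i)})=\ind(\Sigma)$ for large $i$.
\item If $S_i\in\cE_{R_i}(\sigma_i)$ converge to $\Sigma$ in $C^\infty_{loc}$ along a subsequence, then $S_i=\Sigma^{(i)}$ for all large $i$ in that subsequence.
\end{enumerate}
\end{prop}

\begin{proof}
Write $u=u_\Sigma$. Choose a smooth vector field $Z$ near $\Sigma$ that points transversally into $U_-$ and equals $\partial_s$ outside a compact set. Its flow $(p,\tau)\mapsto\phi_\tau(p)$ embeds $\Sigma\times(-\epsilon,\epsilon)$ for some $\epsilon>0$. The \emph{$Z$-graph} of a small function $v$ on part of $\Sigma$ is $\{\tau=v(p)\}$. Define $\mathcal P[v]$ by the formula \eqref{LevelEqn} with $F=v(p)-\tau$. The $Z$-graph solves \eqref{ExpEqn} exactly when $\mathcal P[v]=0$. Outside a compact set it is the graph of $u+v$, and $\mathcal P[v]=\cN[u+v]$.

Let $\zeta=|Z\cdot\mathbf n_\Sigma|$, which is bounded between positive constants. Under a variation of $\Sigma$ with normal velocity $f\nu$, the derivative of $\operatorname{div}\nu+\frac12\x\cdot\nu$ is $-L_\Sigma f$. At $v=0$ we have $Z\cdot\nu=-\zeta$ and $|DF|=\zeta^{-1}$. Therefore
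$$
\mathcal P[v]=L'v+\mathcal Q[v],\qquad L'v=\zeta^{-1}L_\Sigma(\zeta v),
$$
where $\mathcal Q$ vanishes to second order at $0$. We use unweighted H\"older norms on $\Sigma_R$. The drift term in \eqref{NEqn} does not contribute to $\mathcal Q$. So by \eqref{DecayEqn}, for $v$ and $v'$ small in $C^{2,\alpha}$,
\begin{equation}\label{QuadEqn}
\|\mathcal Q[v]-\mathcal Q[v']\|_{0,\alpha}\le C\left(\|v\|_{2,\alpha}+\|v'\|_{2,\alpha}\right)\|v-v'\|_{2,\alpha}.
\end{equation}
Here and below $C$ is independent of $R$.

\emph{Existence.} The coefficients of $L'$ are bounded in $C^1$, apart from the term $\frac12r\partial_r$. After dilating $\Sigma_R$ by the factor $R$, all the coefficients of $R^{-2}L'$ are uniformly bounded in $C^1$. Interior and boundary Schauder estimates at scale $1/R$, together with Lemma \ref{LinearLem}(2), thus give
\begin{equation}\label{SchauderEqn}
\|v\|_{2,\alpha}\le CR^3\left(\|L'v\|_{0,\alpha}+\|v\|_{C^{2,\alpha}(\partial\Sigma_R)}\right).
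\end{equation}
By the Fredholm alternative, the Dirichlet problem for $L'$ on $\Sigma_R$ is uniquely solvable.

Let $R=R_i$ and let $\gamma_i$ be the graph of $g$. By Lemma \ref{FastLem}, $\|g-u\|_{C^{2,\alpha}(\partial\Sigma_R)}\le Ce^{-R}$. Send $v$ to the solution $w$ of $L'w=-\mathcal Q[v]$ with $w=g-u$ on $\partial\Sigma_R$. By \eqref{QuadEqn} and \eqref{SchauderEqn}, for large $R$ this map is a contraction of the ball $\{\|v\|_{2,\alpha}\le R^4e^{-R}\}$ into itself. Its fixed point $v_i$ is smooth up to the boundary by elliptic regularity.

Let $\Sigma^{(i)}$ be the $Z$-graph of $v_i$. Since the flow of $\partial_s$ preserves $|\x|$, we have $\Sigma^{(i)}\in\cE_{R_i}(\sigma_i)$. These hypersurfaces have uniformly bounded curvature and converge to $\Sigma$ in $C^\infty_{loc}$. As $\nul(\Sigma)=0$, Lemma \ref{SpectralLem} completes the proof of (1).

\emph{Uniqueness.} By Lemma \ref{AprioriLem}, $S_i$ lies within distance $\sqrt{2n}$ of $\cC[\sigma_i]$, and hence within $\sqrt{2n}+O(R_i^{-1})$ of $\cC$. So there are $K$ and $\rho$ with $S_i\setminus B_\rho\subset\{|s|\le K\}$ for large $i$. Increase $\rho$ so that $\rho\ge\rho_1$, $Z=\partial_s$ outside $B_{\rho-1}$, and $\|u\|_{C^2}\le\frac12$ on $\{r\ge\rho\}$.

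On an exhausting sequence of balls, $S_i$ is the $Z$-graph of a function $w_i$, and $w_i\to0$ in $C^\infty_{loc}$. Put $d_i=\max_{\Sigma_\rho}|w_i-v_i|$. Since $S_i$ and $\Sigma^{(i)}$ have the same boundary, Lemma \ref{CompareLem} applied to $u+v_i$ gives
\begin{equation}\label{OuterEqn}
|s-u-v_i|\le d_i\quad\text{on }S_i\setminus B_\rho .
\end{equation}
Suppose $d_i>0$ for infinitely many $i$. The functions $(w_i-v_i)/d_i$ have maximum modulus $1$ on $\Sigma_\rho$. By \eqref{OuterEqn} they are bounded by $1$ on each compact set once $i$ is large. Since $\mathcal P[w_i]=\mathcal P[v_i]=0$, they solve linear elliptic equations whose coefficients converge locally smoothly to those of $L'$. A subsequence therefore converges to a bounded $f\ne0$ with $L_\Sigma(\zeta f)=0$. This contradicts Lemma \ref{LinearLem}(1).

So $d_i=0$ for large $i$, and $S_i\subset\Sigma^{(i)}$ by \eqref{OuterEqn}. The two have the same boundary and no closed components, so they are equal.
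\end{proof}

\section{Proof of Theorem \ref{MainThm}}

\begin{proof}[Proof of Item \eqref{I1}]
By Lemma \ref{SpectralLem}, $\cM_m$ is closed. By Proposition \ref{CompactProp}, $\Pi|_{\cM_m}$ is proper, and hence a closed map. The critical points of $\Pi$ form a closed set, and by Theorem \ref{BWThm}(1) they are the degenerate self-expanders. So $\cR_m$ is open.

Fix $\varphi\in\Vemb$ and let $P=\cM_m\cap\Pi^{-1}(\varphi)$, a compact set. By properness, every neighborhood of $P$ contains $\cM_m\cap\Pi^{-1}(\cV')$ for some neighborhood $\cV'$ of $\varphi$. By the local form of the Sard--Smale theorem \cite{Smale}, each point of $P$ has a neighborhood on which the critical values of $\Pi$ form a nowhere dense set. Finitely many of these neighborhoods cover $P$, so $\varphi$ is in the closure of $\cR_m$.

If $\varphi\in\cR_m$, then near each point of $P$ the map $\Pi$ is a diffeomorphism and, by Lemma \ref{SpectralLem}, the index is constant. Hence $P$ is finite and $c_0,\dots,c_m$ are constant near $\varphi$.
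\end{proof}

\begin{proof}[Proof of Item \eqref{I2}]
Suppose first that $\sigma=\sigma_\varphi$ is smooth, and fix finite $R_i\to\infty$. The set $\cE(\sigma)$ is non-empty. This is due to Ilmanen \cite{Ilmanen} and Ding \cite{Ding}; it also follows from Theorem \ref{MMNThm} with $m=0$ and Proposition \ref{CompactProp}. Pick $\Sigma_*\in\cE(\sigma)$. Choose admissible boundaries $R_i\sigma_i$ such that the conclusion of Theorem \ref{MMNThm} holds for $\cE_{R_i}(\sigma_i)$.

Let $\Sigma_1,\dots,\Sigma_l$ be the elements of $\cE(\sigma)$ of index at most $m$. They are non-degenerate, so Proposition \ref{ApproxProp} gives $\Sigma_1^{(i)},\dots,\Sigma_l^{(i)}\in\cE_{R_i}(\sigma_i)$. For large $i$ these are distinct and have the same indices as $\Sigma_1,\dots,\Sigma_l$.

We claim that for large $i$ no other element of $\cE_{R_i}(\sigma_i)$ has index at most $m$. Otherwise, by Proposition \ref{CompactProp}, a subsequence of such elements $S_i$ converges in $C^\infty_{loc}$ to one of the $\Sigma_j$. Then $S_i=\Sigma_j^{(i)}$ by Proposition \ref{ApproxProp}(2), a contradiction. So for large $i$ and each $j\le m$, the set $\cE_{R_i}(\sigma_i)$ has exactly $c_j(\varphi)$ elements of index $j$. Now \eqref{MorseEqn} follows from Theorem \ref{MMNThm}.

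For a general link $\sigma$, note that the hypothesis and the conclusion depend only on $\cE(\sigma)$. We may therefore take $\sigma_0=\sigma$ and $\varphi=\x|_\sigma$, and replace $(k,\alpha)$ by $(2,\alpha/2)$. Let $\theta$ be a $C^{2,\alpha}$ diffeomorphism from a smooth closed manifold onto $\sigma$. Mollifying gives smooth embeddings $\theta_i$ into $\Sph^n$ with $\theta_i\to\theta$ in $C^{2,\alpha/2}$. The maps $\varphi_i=\theta_i\circ\theta^{-1}$ converge to $\varphi$ and have smooth images. By Item \eqref{I1}, for large $i$ they lie in $\cR_m$ and have the same $c_0,\dots,c_m$ as $\varphi$. So the smooth case applies.
\end{proof}

\begin{proof}[Proof of Items \eqref{I3} and \eqref{I4}]
Suppose $\varphi\in\cR_m$ and $c_m(\varphi)=0$. Then $m\ge1$ by \eqref{MorseEqn}. The inequalities \eqref{MorseEqn} for $m$ and $m-1$ bound the same sum from opposite sides, so
\begin{equation}\label{GapEqn}
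\sum_{j\le m}(-1)^jc_j(\varphi)=1 .
\end{equation}
Taking $m$ large proves Item \eqref{I3}.

By Lemma \ref{SpectralLem}, the set $\{\ind\le m\le\ind+\nul\}$ is closed in $\cM_m$. Its image under $\Pi$ is therefore closed, so $\cG_m$ is open. Over $\cV\subset\cG_m$ the condition $\ind\le m$ is equivalent to the open condition $\ind+\nul<m$. So $\cU$ is open, and $\Pi|_\cU$ is proper by Item \eqref{I1}. At any point of the dense set $\cV\cap\cR_m$ one has $c_m=0$, and \eqref{GapEqn} shows that the degree is $1$.
\end{proof}

\section{Proof of Theorem \ref{SurfaceThm}}

We will find, in each isotopy class, a link with exactly one self-expander. The first lemma holds in all dimensions. It is a version of the familiar dilation argument for star-shaped flows; compare \cite{Ding} and \cite[Section 5]{BWCompact}.

\begin{lem}\label{UniqueLem}
Let $\sigma$ be a smooth link with $h=\operatorname{div}_\cC N|_\sigma>0$. At most one $\Sigma\in\cE(\sigma)$ is contained in $\Omega_+$. Such a $\Sigma$ projects radially and diffeomorphically onto $\omega_+$, and $\ind(\Sigma)=\nul(\Sigma)=0$.
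\end{lem}

\begin{proof}
Let $\Sigma_1,\Sigma_2\in\cE(\sigma)$, possibly equal, lie in $\Omega_+$. By \eqref{NEqn} and \eqref{DecayEqn}, their graph functions satisfy $\partial_r(u/r)=(2h+o(1))r^{-3}$, and so
\begin{equation}\label{AngleEqn}
u/r=-(h+o(1))\,r^{-2}.
\end{equation}
Fix $\lambda_1>1$ and consider the pairs $(x,\lambda)\in\Sigma_1\times[\lambda_1,\infty)$ with $\lambda x\in\Sigma_2$. The quantities $y/r$ and $s/r$ are constant on rays, so \eqref{AngleEqn} bounds $|x|$. Then $x$ lies in a compact subset of $\Omega_+$, and Lemma \ref{AprioriLem}(1) bounds $\lambda$. If such pairs exist, there is thus one with largest $\lambda$. Writing $\lambda^2=1+1/t$, we get a first time of contact $t>0$ of the smooth flows $\sqrt{1+t}\,\Sigma_1$ and $\sqrt t\,\Sigma_2$. This contradicts the strong maximum principle. Exchanging $\Sigma_1$ and $\Sigma_2$, we conclude that points of $\Sigma_1$ and $\Sigma_2$ on a common ray coincide.

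The complement of $\Omega_+$ is connected, contains the origin and misses $\Sigma_j$. So each ray in $\Omega_+$ starts in the side $U_-$ of $\Sigma_j$ and ends in the side $U_+$. It follows that $\Sigma_1=\Sigma_2=\Sigma$, and that each such ray meets $\Sigma$ exactly once.

Hence $\eta=\x\cdot\mathbf n_\Sigma\ge0$ for the normal pointing into $U_+$, and $\eta$ does not vanish identically on any component. Differentiating \eqref{ExpEqn} along dilations gives $L_\Sigma\eta=-\eta$. So $\eta>0$ by the strong maximum principle, and the radial projection is a diffeomorphism. Finally, for compactly supported $f$,
$$
Q_\Sigma[f]=\int_\Sigma\left(\eta^2|\nabla(f/\eta)|^2+f^2\right)e^{|\x|^2/4}.
$$
So every eigenvalue of $-L_\Sigma$ is at least $1$.
\end{proof}

Next we show that a sufficiently small cluster of curves detaches from the rest of the link. The proof localizes the hyperboloid barriers of Ecker \cite{Ecker}. Let $D_\delta(e)\subset\Sph^2$ be the open round disk of radius $\delta$ about $e$.

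\begin{lem}\label{SplitLem}
For each $\delta\in(0,\pi/2)$ there is an $\epsilon=\epsilon(\delta)\in(0,\delta)$ with the following property. Let $\sigma=\sigma'\cup\sigma''\subset\Sph^2$ be a link with $\sigma'\subset\bar D_\epsilon(e)$ and $\sigma''\cap D_\delta(e)=\emptyset$. Then no component of a $\Sigma\in\cE(\sigma)$ has ends along both $\sigma'$ and $\sigma''$.
\end{lem}

\begin{proof}
Take $e=(0,0,1)$ and write $\varrho=(x_1^2+x_2^2)^{1/2}$. Choose $\ell\ge10$ so large that
$$
K=\{x_3\ge\ell-5,\ \varrho\le4\max(1,x_3/\ell)\}
$$
has distance greater than $2$ from the complement of the cone over $D_\delta(e)$. Choose $\epsilon$ with $\tan\epsilon\le1/(4\ell)$. By Lemma \ref{AprioriLem}(1), for $0<t\le1$ the set $\sqrt t\,\Sigma\cap K$ lies within distance $2\sqrt t$ of $\cC[\sigma']$. Hence on this set
\begin{equation}\label{ThinEqn}
\varrho\le2\sqrt t+\frac{x_3+2}{4\ell}.
\end{equation}
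In particular, $\Sigma$ misses $\{x_3\ge\ell,\ \varrho=4x_3/\ell\}$.

In the cylinder $K_0=\{|x_3-\ell|\le5,\ \varrho\le4\}$, the estimate \eqref{ThinEqn} gives $\varrho\le2\sqrt t+\frac12$. So the flow never meets the lateral boundary of $K_0$. Consider
$$
f=\varrho^2-\tfrac12(x_3-\ell)^2+\tfrac t2 .
$$
The trace of $D^2f$ over any plane is at least $1$, so $f$ is a strict subsolution of the heat equation along the flow. It is negative where the flow meets the top or bottom of $K_0$, and it is at most $\frac14+o(1)$ on $\sqrt t\,\Sigma\cap K_0$ as $t\to0$. So $f\le\frac14$ on $\Sigma\cap K_0$ at $t=1$. Hence $\Sigma$ misses the disk $\{x_3=\ell,\ \varrho\le4\}$, where $f\ge\frac12$.

We have shown that $\Sigma$ misses the boundary of $\{x_3\ge\ell,\ \varrho\le4x_3/\ell\}$. This region contains the ends along $\sigma'$ and none of those along $\sigma''$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{SurfaceThm}]
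By the Schoenflies theorem, a link in $\Sph^2$ is determined up to isotopy by the way its circles are nested, as seen from a point not on it. Any nesting pattern can be realized by the following recursion, starting from a hemisphere. Given a round disk that is to contain $l$ outermost circles, choose disjoint disks $D_\delta(e_1),\dots,D_\delta(e_l)$ inside it. Take the circles $\partial D_{\epsilon(\delta)}(e_j)$, and continue inside each $D_{\epsilon(\delta)}(e_j)$.

Since $\Vemb$ is open in the $C^1$ topology, any element of $\cV$ can be joined within $\cV$, by line segments, to an embedding into $\Sph^2$ with smooth image. Composing with a smooth isotopy of $\Sph^2$, we find $\varphi\in\cV$ such that $\sigma=\sigma_\varphi$ is produced by the recursion.

By Theorem \ref{MainThm}\eqref{I2} with $m=0$, there is a $\Sigma\in\cE(\sigma)$. Of any two circles of $\sigma$, one does not lie inside the other. So by Lemma \ref{SplitLem} they belong to different components of $\Sigma$. As there are no closed components, each component $\Sigma'$ is asymptotic to the boundary of a single round convex cone $\Omega$.

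Let $\lambda\ne0$ be a linear function that is non-positive on $\Omega$. Then $\mathscr L_{\Sigma'}\lambda=\lambda/2$, and $\limsup\lambda\le0$ at infinity on $\Sigma'$ by Proposition \ref{EndProp}. Since $\Sigma'$ is not a plane, the strong maximum principle gives $\lambda<0$ on $\Sigma'$. Thus $\Sigma'\subset\Omega$. By Lemma \ref{UniqueLem}, $\Sigma'$ is a uniquely determined disk with index and nullity zero.

Hence $\varphi$ is a regular value, and $\Pi^{-1}(\varphi)$ is the single point $(\varphi,\Sigma)$, of index zero. Each component of $\Pi^{-1}(\cV)$ is open and closed in a single type, so it has a degree by Theorem \ref{BWThm}. Evaluating at $\varphi$, the degree is $1$ for the component of $(\varphi,\Sigma)$ and $0$ for the others.

Finally, let $\Gamma$ have link $\sigma_0$. If $(\varphi,\Sigma)$ lies in $\ACE^{k,\alpha}_2(\Gamma)$, then $\Gamma$ is a union of disks. Conversely, if $\Gamma$ is a union of disks, then a parameterization of the ends of $\Sigma$ with trace $\varphi$ extends over $\Gamma$, because every diffeomorphism of a circle extends to the disk. This gives the last assertion.
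\end{proof}

\section{Proof of Theorem \ref{AppThm}}

We split the self-expanders into two open and closed classes that are exchanged by $T$. A splitting of this kind is used for a different purpose in \cite{HMW}. Here it comes from the Euler characteristic $\chi$, and it is incompatible with an odd total degree.

\begin{proof}[Proof of Theorem \ref{AppThm}]
Take $\sigma_0=\sigma$ and let $\cV$ be a small ball about $\varphi_0=\x|_\sigma$. Label the sides of $\sigma_\varphi$ continuously for $\varphi\in\cV$. For $(\varphi,\Sigma)\in\Pi^{-1}(\cV)$ and large $\rho$, set
$$
e(\Sigma)=\chi(\bar U_+\cap\bar B_\rho)-\chi(\bar U_-\cap\bar B_\rho).
$$
By Proposition \ref{EndProp}, $\Sigma$ is transverse to all spheres about the origin beyond a radius that is locally uniform in $\varphi$. So $e$ does not depend on $\rho$ and is locally constant on $\Pi^{-1}(\cV)$. The manifold $\Sigma\cap\bar B_\rho$ has odd dimension and boundary diffeomorphic to $\sigma$. Hence
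$$
\chi(\bar U_+\cap\bar B_\rho)+\chi(\bar U_-\cap\bar B_\rho)=1+\chi(\Sigma\cap\bar B_\rho)=1+\tfrac12\chi(\sigma),
$$
which is odd. So $e$ never vanishes.

The bijection $(\varphi,\Sigma)\mapsto(T\circ\varphi\circ T^{-1},T\Sigma)$ of $\cM$ preserves index and nullity, and it preserves the fiber over $\varphi_0$. For $\varphi$ near $\varphi_0$ it changes the sign of $e$, because $T$ exchanges the sides.

Suppose $\varphi_0\in\cG_m$. Shrink $\cV$ so that $\cV\subset\cG_m$, and let $\cU=\cM_m\cap\Pi^{-1}(\cV)$. The sets $\cU_\pm=\cU\cap\{\pm e>0\}$ are open and closed in $\cU$. By Theorem \ref{MainThm}\eqref{I4} and Theorem \ref{BWThm}(2), they have degrees $d_\pm$ with $d_++d_-=1$. For $\varphi\in\cR_m$ close to $\varphi_0$, however,
$$
d_+=\deg(\Pi|_{\cU_+},\varphi)=\deg(\Pi|_{\cU_-},T\circ\varphi\circ T^{-1})=d_- .
$$
This is impossible. So some $\Sigma\in\cE(\sigma)$ has $\ind(\Sigma)\le m\le\ind(\Sigma)+\nul(\Sigma)$. A second one is $T\Sigma$, since $e(T\Sigma)=-e(\Sigma)\ne e(\Sigma)$.

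If the index were bounded on $\cE(\sigma)$, then $\Pi^{-1}(\varphi_0)$ would be compact by Theorem \ref{MainThm}\eqref{I1}. The upper semicontinuous function $\ind+\nul$ would then be bounded on it, contrary to what we have just shown.
\end{proof}

\appendix

\section{Sharpness of Theorem \ref{MainThm}}

\begin{proof}[Proof of Proposition \ref{SharpProp}]
(1) Write points of $\R^{n+1}$ as $(w,z)\in\R^2\times\R^{n-1}$. Let $\lambda=(2n)^{-1/2}$, $f=|w|^2-\lambda^2|z|^2$ and $\sigma=\{f=0\}\cap\Sph^n$. Since $w$ has at least two components, the trace of $D^2f$ over any hyperplane is at least $2-2n\lambda^2=1$. In particular, Lemma \ref{UniqueLem} applies with $\Omega_+=\{f<0\}$.

On any $\Sigma\in\cE(\sigma)$ the function $f$ is bounded, by Proposition \ref{EndProp}. By \eqref{DriftEqn} and \eqref{PsiEqn}, for $\epsilon>0$ the function $F=f+1-\epsilon\psi$ satisfies $\mathscr L_\Sigma F\ge F$ and tends to $-\infty$. So $F\le0$, and letting $\epsilon\to0$ gives $\Sigma\subset\{f\le-1\}$. As $\cE(\sigma)$ is non-empty, it consists of a single non-degenerate $\Gamma$ of index zero, which is a radial graph over $\omega_+\cong B^2\times\Sph^{n-2}$.

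Take $\sigma_0=\sigma$ and consider the path $\varphi_t(w,z)=(tw,z)$, $1\le t\le\lambda^{-2}$, in $\Vemb$. The degree of $\Pi$ on $\ACE_n^{k,\alpha}(\Gamma)$ at $\varphi_1$ is $1$. For $t=\lambda^{-2}$ the cone is $\{|z|=\lambda|w|\}$. Since $z$ also has at least two components, the argument above shows that every self-expander asymptotic to this cone lies in $\{|z|<\lambda|w|\}\subset\{w\ne0\}$.

Suppose such a self-expander were parameterized by a map $\mathbf f$ on $\Gamma$ with trace $\varphi_t$. Dilate a circle $\sigma\cap\{z=z_0\}$ by a large factor and lift it to the end of $\Gamma$. The lifted loop is contractible in $\Gamma$, because $z/|z|$ is nearly constant on it. But the $w$-component of its image under $\mathbf f$ winds once around $0$, a contradiction. So the fiber over $\varphi_t$ is empty, and $\varphi_t$ is a regular value of degree $0$.

(2) For each $n\ge7$ there is a non-flat area-minimizing cone $\cC\subset\R^{n+1}$ with smooth link $\sigma$ \cite{BDG,Lawson}. Suppose $\Sigma\in\cE(\sigma)$. Since $\cN[0]=0$, Lemma \ref{FastLem} shows that $u_\Sigma$ and its derivatives are $O(e^{-r})$. By \eqref{MonoEqn} and the minimizing property of $\cC$, as $\rho\to\infty$,
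\begin{align*}
n\,\cH^n(\Sigma\cap B_\rho)+\frac12\int_{\Sigma\cap B_\rho}|\x^\perp|^2
&\le n\,\cH^n(\cC\cap B_\rho)+o(1)\\
&\le n\,\cH^n(\Sigma\cap B_\rho)+o(1).
\end{align*}
Hence $\x^\perp=\mathbf 0$ on $\Sigma$. So $\Sigma$ is smooth and dilation invariant, and is therefore a hyperplane. This contradicts the fact that $\cC$ is not flat.
\end{proof}

\end{document}
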